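# Norm limits for blocks of permutation-invariant random matrices: a necessary and sufficient condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lenczewski described the limit moments of blocks of random matrices under partial traces, allowing blocks of size $o(n)$. We prove convergence of the operator norms of all polynomials in the blocks. The matrices need only be invariant under signed permutations, and within this class we find the necessary and sufficient condition. The underlying theorem characterizes the deterministic matrices that one random signed permutation makes strongly asymptotically free from all other deterministic matrices. As an application we determine the extreme eigenvalues of random subsets of equiangular tight frames and Fourier frames.

## 1. Introduction

Logarithms are to base 2. For $M\in M_n(\mathbb C)$, let $\operatorname{tr}M$ be the normalized trace and $M^\circ=M-(\operatorname{tr}M)I$. Let $M_S$ be the principal submatrix indexed by $S\subset[n]$, and put
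$$\|M\|_{\max}=\max_{i,j}|M_{ij}|,\qquad \|M\|_{(p)}=\max_{|S|\le p}\|M_S\|.$$

### 1.1 Previous results

Partition $[n]$ into nonempty sets $I_1,\dots,I_r$ with $|I_q|/n\to d_q\ge0$. Let $D=(D_1,\dots,D_r)$ be the corresponding coordinate projections, and let $\operatorname{tr}_qM=|I_q|^{-1}\operatorname{Tr}(D_qM)$. The *symmetric blocks* of $Y$ are $Y_{qq}=D_qYD_q$ and $Y_{qs}=D_qYD_s+D_sYD_q$ for $q\ne s$.

Lenczewski's main theorem [20, Theorem 6.1] concerns independent, uniformly bounded Hermitian matrices $Y(u,n)$ that are asymptotically free from each other and from $D$. It states that
$$\mathbb E\operatorname{tr}_q\big(Y_{q_1s_1}(u_1,n)\cdots Y_{q_ms_m}(u_m,n)\big)\to\Psi_q\big(\widehat\gamma_{q_1,s_1}(u_1)\cdots\widehat\gamma_{q_m,s_m}(u_m)\big).\tag{1}$$
The right side is a vacuum expectation on the matricially free Fock space.

When some $d_q=0$, a further hypothesis is needed. Take $r=2$, $I_2=\{n\}$ and $Y=\operatorname{diag}(1,-1,1,\dots)$. The hypotheses hold and $Y_{12}=0$, whereas $\Psi_2(\widehat\gamma_{1,2}^{\,2})=1$.

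The strongest related results I know are the following.

* **Moments.** For unitarily invariant matrices, the low-rank regime is described by type B, cyclic monotone and conditional freeness [24, 11, 9]. Anderson and Farrell [1] obtained asymptotic freeness from signed permutations and Hadamard matrices. Independent permutation-invariant matrices are asymptotically free over the diagonal [2].
* **Norms.** Strong convergence originates with Haagerup and Thorbjørnsen [16]. Jointly with deterministic matrices, it is known for GUE [22], Haar unitary [12] and Wigner matrices [6], and outliers are treated in [5]. It extends to general Gaussian matrices and to sums of many small independent matrices [3, 8, 4]. It also holds for random permutation matrices themselves [7, 10].
* **Random blocks of a deterministic matrix.** The random paving estimates of Bourgain–Tzafriri and Tropp [26] bound the norm but do not give its limit. Kunisky [18] found the limiting spectral distribution for incoherent projections. He lists the limits of the extreme eigenvalues as open problems [18, §1.4, Problems 2 and 5], following [13, 21].

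### 1.2 New results

A *tuple* is a finite tuple of self-adjoint contractions in a unital C\*-algebra with a tracial state. In a sequence of tuples the length is fixed, and $n$ may run over any infinite set.

Write $X_n\approx X_n'$ if, for every noncommutative polynomial $P$, the norms of $P(X_n)$ and $P(X_n')$ differ by $o(1)$, and so do their traces. If $X_n'=x$ is constant, write $X_n\to x$. The trace of a limit need not be faithful. For tuples with faithful traces, $X*X'$ denotes the joint tuple in the reduced free product.

Define
$$\kappa(M)=\max_{k\ge0}\ \max_{S_1,\dots,S_{2^k}}\ \min_i\|M_{S_i}\|,$$
where the $S_i$ are pairwise disjoint nonempty sets of size at most $k+2$. Then
$$\|M\|_{\max}\le\kappa(M)\le\|M\|_{(2+\log n)}\le(2+\log n)\|M\|_{\max}.$$

Call a sequence of tuples $B_n$ in $M_n(\mathbb C)$

* *spread* if $\kappa(w(B_n)^\circ)\to0$ for every monomial $w$;
* *uniformly spread* if $\|w(B_n)^\circ\|_{(2+\log n)}\to0$ for every monomial $w$;
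* *balanced* if $\langle w(B_n)^\circ\xi,\xi\rangle\to0$ for every monomial $w$, where $\xi=n^{-1/2}(1,\dots,1)$.

Diagonal tuples are balanced.

**Theorem A.** *Let $B_n$ be deterministic tuples in $M_n(\mathbb C)$, and let $W_n$ be a uniformly random signed permutation matrix. The following are equivalent.*

1. *$B_n$ is spread.*
2. *For every sequence of deterministic tuples $A_n$ in $M_n(\mathbb C)$,*
$$(A_n,\ W_nB_nW_n^*)\approx A_n*B_n\quad\text{in probability.}$$
3. *The same holds when $A_n$ is the projection onto the first $\lfloor\delta n\rfloor$ coordinates, for each $\delta\in(0,1)$.*

*If $B_n$ is uniformly spread, the convergence is almost sure. If $A_n$ is balanced, both convergence statements also hold for unsigned permutations.*

We next describe the limit of the blocks. Let $y=(y_1,\dots,y_t)$ be free variables with compactly supported laws $\mu_u$, generating the reduced free product $\mathcal B$ of the algebras $C(\operatorname{supp}\mu_u)$. Let $\mathsf p=(\mathsf p_1,\dots,\mathsf p_r)$ be the minimal projections of $\mathbb C^r$, with traces $d_1,\dots,d_r$.

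On the algebraic free product of $\mathbb C^r$ and $\mathcal B$, define a linear functional $\psi_q$ as follows. Set $\psi_q(\mathsf p_s)=\delta_{qs}$, and let $\psi_q$ vanish on every alternating product of centered elements with at least one factor from $\mathcal B$. This is a state (see Section 2). Let $\pi_q$ be its GNS representation.

**Theorem B.** *Let $Y=(Y(1,n),\dots,Y(t,n))$ be independent random Hermitian matrices, each invariant in law under conjugation by signed permutations. Assume that $\mathbb P(\|Y(u,n)\|\le C)\to1$ and that the spectral distribution of $Y(u,n)$ tends to $\mu_u$ in probability. Consider the condition*
$$\kappa\big((Y(u,n)^m)^\circ\big)\to0\ \text{ in probability, for all }u,m.\tag{S}$$

*(a) Suppose (S) holds. For every sequence of partitions as above and every polynomial $P$,*
$$\operatorname{tr}_qP(D,Y)\to\psi_q(P(\mathsf p,y))\quad\text{in probability.}$$
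*For products of symmetric blocks, this limit is the right side of (1). If $d_q=0$, then even*
$$\big\|D_qP(D,Y)D_q-\psi_q(P(\mathsf p,y))D_q\big\|\to0\quad\text{in probability.}$$

*(b) Suppose the spectrum of each $Y(u,n)$ tends to $\operatorname{supp}\mu_u$ in Hausdorff distance, in probability. Then*
$$\|P(D,Y)\|\to\max_{q\le r}\|\pi_q(P(\mathsf p,y))\|\quad\text{in probability}$$
*for all such partitions and all $P$ if and only if (S) holds.*

Bounded unitarily invariant matrices satisfy (S). Indeed, concentration on the sphere and polarization give $\|(Y^m)^\circ\|_{\max}=O(\sqrt{\log n/n})$ with probability tending to one. Gaussian matrices with block variances are polynomials in $D$ and GUE matrices. So Theorem B covers the ensembles treated in [20]. It also covers matrices whose only randomness is a signed permutation.

**Corollary C.** *Let $B_n$ be orthogonal projections with $\operatorname{tr}B_n\to\beta\in(0,1)$ and $\|B_n^\circ\|_{\max}=o(1/\log n)$. Let $R\subset[n]$ be uniformly random given its size, with $|R|/n\to\alpha\in(0,1)$ almost surely. Put*
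$$r_\pm=\big(\sqrt{\alpha(1-\beta)}\pm\sqrt{\beta(1-\alpha)}\big)^2.$$
*Almost surely, the smallest nonzero eigenvalue of $(B_n)_R$ tends to $r_-$. The largest tends to $r_+$ if $\alpha+\beta\le1$, and to $1$ otherwise.*

The projection associated with an equiangular tight frame has $\|B_n^\circ\|_{\max}\le(n-1)^{-1/2}$. Random Fourier frames satisfy the hypothesis by the proof of the next corollary. Thus Corollary C answers the two problems from [18].

**Corollary D.** *Let $\Phi_n$ be deterministic unitaries with $\|\Phi_n\|_{\max}=o((\log n)^{-3/2})$, for instance Fourier matrices. Let $V_n=W_n\Phi_nW_n'$, where $W_n,W_n'$ are independent uniform signed permutations. For all deterministic tuples $A_n,B_n$, almost surely $(A_n,V_nB_nV_n^*)\approx A_n*B_n$.*

For Haar unitaries and strongly convergent tuples, this is due to Collins and Male [12]. For Hadamard constructions of this type, [1] gives convergence of traces only.

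**The logarithm is sharp.** Fix $K\ge1$. Let $n$ and $\ell$ be powers of 2 with $K\log n\le\ell<2K\log n$. Let $B_n$ be the direct sum of $n/\ell^2$ copies of the matrix $(\ell^{-1}(-1)^{x\cdot x'})$ indexed by $\mathbb F_2^{2\log\ell}$. Then $B_n^2=I$, $\operatorname{tr}B_n=0$ and $\|B_n\|_{\max}\le1/(K\log n)$. Each summand is constant on the $\ell\times\ell$ submatrix indexed by the vectors $(z,z)$. Taking $k=\log(n/\ell^2)$ gives $\kappa(B_n)\ge(k+2)/\ell\ge1/(3K)$ for large $n$. So in Theorem A, an entry bound $o(1/\log n)$ suffices, and no bound $\varepsilon/\log n$ does.

### 1.3 Method and conventions

We let the matrices act on vector-valued functions of low degree on the symmetric group. There an explicit averaging operator approximately satisfies the "ping-pong" relations of a free product. A penalization argument then removes exceptional coordinates, one scale at a time.

Restriction to low-degree subspaces is also the basis of [4]. The use of universal Toeplitz-type relations for strong convergence appears in Shlyakhtenko's appendix to [22] and in [15]. The dimension-free form of $\kappa$ is analogous to the bounds of [19].

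Random objects for different $n$ are taken independent. We use two standard inequalities.

* **Hanson–Wright** [23]. For independent uniform signs $s_i$ and a complex matrix $C$,
$$\mathbb P\Big(\Big|\sum_{i\ne j}C_{ij}s_is_j\Big|>\varepsilon\Big)\le4\exp\Big(-c\min\big(\varepsilon^2/\|C\|_{HS}^2,\ \varepsilon/\|C\|\big)\Big).$$
* **Maurey's inequality.** If $\phi:\mathfrak S_n\to\mathbb C$ satisfies $|\phi(\sigma\circ(i\,j))-\phi(\sigma)|\le c_i$ for all $i<j$, then
$$\mathbb P(|\phi-\mathbb E\phi|>\varepsilon)\le4\exp\Big(-\varepsilon^2\big/\big(4\textstyle\sum_i c_i^2\big)\Big).$$
This is Azuma's inequality for the martingale that reveals $\sigma(1),\sigma(2),\dots$.

## 2. Free products with non-faithful traces

Let $(\mathcal A_i,\tau_i)$, $i=1,2$, be unital C\*-algebras with tracial states. Put $\bar i=3-i$, $\mathcal A_i^\circ=\ker\tau_i$ and $H_i=L^2(\mathcal A_i,\tau_i)=\mathbb C\hat1\oplus H_i^\circ$.

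The algebraic unital free product $\mathcal C_0$ is spanned by $1$ and the *reduced words*, that is, the alternating products of centered elements. Let $E_i:\mathcal C_0\to\mathcal A_i$ be the identity on $\mathcal A_i$ and zero on reduced words containing a letter from $\mathcal A_{\bar i}$. The free product trace is $\tau=\tau_1E_1=\tau_2E_2$.

Given Hilbert spaces $\mathcal E_1,\mathcal E_2$, let
$$\mathcal F=\bigoplus_{m\ge0}\ \bigoplus_{i_1\ne i_2\ne\dots\ne i_{m+1}}H_{i_1}^\circ\otimes\dots\otimes H_{i_m}^\circ\otimes\mathcal E_{i_{m+1}}.$$
We call $m$ the *level*. If $\mathcal F_i$ is the part with $i_1=i$, then
$$\mathcal F_i=\mathcal E_i\oplus(H_i^\circ\otimes\mathcal F_{\bar i}),\qquad\mathcal F=\mathcal E_i\oplus(H_i\otimes\mathcal F_{\bar i}).\tag{2}$$

Given representations $\rho_i$ of $\mathcal A_i$ on $\mathcal E_i$, let $\mathcal A_i$ act on $\mathcal F$ by $\rho_i\oplus(\mathrm{GNS}\otimes1)$. This defines a *Fock representation* $\lambda$ of $\mathcal C_0$. It satisfies $\lambda(\mathcal A_i^\circ)\mathcal F_{\bar i}\perp\mathcal F_{\bar i}$, and the compression of $\lambda(x)$ to $\mathcal E_i$ is $\rho_i(E_ix)$.

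Let $\|x\|_*$ be the supremum of $\|\lambda(x)\|$ over all Fock representations, and let $\mathcal C$ be the resulting C\*-algebra. This is the vertex-reduced free product of Fima and Germain [14]. It contains $\mathcal A_1$ and $\mathcal A_2$, and each $E_i$ extends to a conditional expectation.

Every Fock representation is a direct sum of Fock representations with a cyclic vector in $\mathcal E_1$ or $\mathcal E_2$. Therefore
$$\|x\|_*\le c\iff E_i\big(z^*(c^2-x^*x)z\big)\ge0\ \text{ for all }z\in\mathcal C_0,\ i=1,2.\tag{3}$$
If $\tau_i$ is faithful, the $i$-th condition is equivalent to $\tau(z^*(c^2-x^*x)z)\ge0$ for all $z$. To see this, replace $z$ by $za$ with $a\in\mathcal A_i$. So if $\tau_2$ is faithful, only $i=1$ is needed in (3). If both traces are faithful, $\mathcal C$ is the reduced free product.

For faithful traces and $\mathcal H_0=\mathcal H$, the next lemma is essentially Hasegawa's universal property [17]. We prove the version we need.

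**Lemma 2.1 (ping-pong).** *Let $\pi$ be a representation of $\mathcal C_0$ on $\mathcal H$. Let $\mathcal K_1\perp\mathcal K_2$ be closed subspaces with $\pi(\mathcal A_i^\circ)\mathcal K_i\perp\mathcal K_i$. If $\mathcal H_0\subset\mathcal K_1\oplus\mathcal K_2$ is invariant, then $\|\pi(x)|_{\mathcal H_0}\|\le\|x\|_*$ for all $x\in\mathcal C_0$.*

*Proof. Step 1: reduction to $\mathcal H=\mathcal K_1\oplus\mathcal K_2$.* Put $\mathcal K=\mathcal K_1\oplus\mathcal K_2$, and build $\mathcal F$ from two copies of $\mathcal K^\perp$. For each $i$, (2) identifies $\mathcal K\oplus\mathcal F$ with $\mathcal H\oplus(H_i\otimes\mathcal F_{\bar i})$. Let $\mathcal A_i$ act there by $\pi\oplus(\mathrm{GNS}\otimes1)$. The action on $\mathcal H_0$ is unchanged. The subspaces $\mathcal K_i\oplus\mathcal F_{\bar i}$ satisfy the hypothesis and span the new space.

So assume $\mathcal H_0=\mathcal H=\mathcal K_1\oplus\mathcal K_2$, and let $F_i$ be the projection onto $\mathcal K_i$.

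*Step 2: removing a Fock representation.* We have $F_i\pi(a)F_i=\tau_i(a)F_i$ for $a\in\mathcal A_i$. Hence $J_i(\hat a\otimes v)=\pi(a)v$ defines an equivariant isometry $H_i\otimes\mathcal K_i\to\mathcal H$. The orthogonal complement $\mathcal E_i$ of its range is $\mathcal A_i$-invariant, and
$$\mathcal K_{\bar i}=\mathcal E_i\oplus J_i(H_i^\circ\otimes\mathcal K_i).$$
Iterating this identity shows that
$$\hat a_1\otimes\dots\otimes\hat a_m\otimes v\mapsto\pi(a_1\cdots a_m)v$$
embeds the Fock representation over $\mathcal E_1,\mathcal E_2$ isometrically into $\pi$, taking $\mathcal F_{\bar i}$ into $\mathcal K_i$. Its range reduces $\pi$, $F_1$ and $F_2$, and the bound holds there. Passing to the orthogonal complement, we may assume $\mathcal E_1=\mathcal E_2=0$.

*Step 3: averaging over levels.* Now for every $m\ge1$, the same formula defines a unitary from
$$\bigoplus_{i_1\ne\dots\ne i_m}H_{i_1}^\circ\otimes\dots\otimes H_{i_m}^\circ\otimes\mathcal K_{i_m}$$
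onto $\mathcal H$. Let $\lambda$ be the Fock representation built from two copies of $\mathcal H$, with $\rho_i=\pi|_{\mathcal A_i}$. The inverse of the unitary is an isometry $V_m$ from $\mathcal H$ into level $m$ of $\lambda$. For $a\in\mathcal A_i^\circ$ and $m\ge2$,
$$\lambda(a)V_m=V_{m+1}F_{\bar i}\pi(a)F_i+V_mF_{\bar i}\pi(a)F_{\bar i}+V_{m-1}F_i\pi(a)F_{\bar i}.$$
To check this, apply both sides to $\pi(a_1\cdots a_m)v$. If $i_1\ne i$, only the first term occurs. If $i_1=i$, the other two terms correspond to $aa_1=(aa_1)^\circ+\tau_i(aa_1)$.

The isometry $V=N^{-1/2}\sum_{m=2}^{N+1}V_m$ therefore satisfies $\|\lambda(a)V-V\pi(a)\|\le4\|a\|N^{-1/2}$. Letting $N\to\infty$ gives $\|\pi(x)\|\le\|\lambda(x)\|$. ∎

**Lemma 2.2.** *(a) If $z\in\mathcal A_i$, $z\ge0$ and $\tau_i(z)=0$, then $zxz=zE_i(x)z$ for all $x\in\mathcal C$.*

*(b) A closed ideal $J\subset\mathcal C$ with $\tau(J)=0$ and $J\cap\mathcal A_1=J\cap\mathcal A_2=0$ is zero.*

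*Proof.* (a) Since $\tau_i$ is tracial, $z$ acts as zero on $H_i$. By (2), $\lambda(z)$ is supported on $\mathcal E_i$, where $\lambda(x)$ compresses to $\rho_i(E_ix)$.

(b) Let $0\le x\in J$ and $z=E_ix$. Then $\tau_i(z)=0$, so $z^3=zxz\in J\cap\mathcal A_i$, and $z=0$. Thus both $E_i$ vanish on $J$. Since $J$ is an ideal, it acts as zero in every Fock representation. ∎

By a diagonal argument, every sequence of tuples has a convergent subsequence. The limit algebra is the completion of the polynomial algebra in the limiting seminorm.

**Lemma 2.3.** *Let $A_n\to a$ and $B_n\to b$, where $a$ generates $\mathcal A_1$ and $b$ generates $\mathcal A_2$.*

*(a) Suppose $A_n$ and $B_n$ lie in one tracial algebra. Suppose also that, for all $P$, the trace of $P(A_n,B_n)$ tends to $\tau(P(a,b))$ and $\limsup\|P(A_n,B_n)\|\le\|P(a,b)\|_*$. Then $(A_n,B_n)\to(a,b)$ in $(\mathcal C,\tau)$.*

*(b) If $A_n$ and $B_n$ have faithful traces, then $A_n*B_n\to(a,b)$ in $(\mathcal C,\tau)$.*

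*Proof.* (a) Along any free ultrafilter, the limit of $\|P(A_n,B_n)\|$ defines a C\*-seminorm on $\mathcal C$. It dominates $|\tau|$ and agrees with the norm on each $\mathcal A_i$. Its kernel is zero by Lemma 2.2(b), so it equals the norm.

(b) The reduced free product is defined by the Fock representation with $\mathcal E_1=H_1$ and $\mathcal E_2=0$. Any Hilbert space ultraproduct of these representations, for $A_n*B_n$, is a representation of $\mathcal C_0$ satisfying Lemma 2.1 with $\mathcal H_0=\mathcal H$. This gives the upper bound on norms. The traces converge by freeness, so (a) applies. ∎

For faithful limit traces, (b) is a theorem of Skoufranis [25]. Passing to convergent subsequences in (b) gives, for tuples with faithful traces,
$$A_n\approx A_n'\quad\Longrightarrow\quad A_n*B_n\approx A_n'*B_n.\tag{4}$$

## 3. An averaging operator on the symmetric group

Let $\mathcal L=L^2(\mathfrak S_n;\mathbb C^n)$, with the uniform probability measure, and let $U_\sigma e_j=e_{\sigma(j)}$. A matrix $M$ acts pointwise on $\mathcal L$. So does the random matrix
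$$\widetilde M(\sigma)=U_\sigma^*MU_\sigma=(M_{\sigma(i)\sigma(j)})_{i,j}.$$

Let $\mathcal P_p$ be the span of the indicators of the events $\{\sigma(j_1)=x_1,\dots,\sigma(j_p)=x_p\}$, and let $\mathcal L_p=\mathbb C^n\otimes\mathcal P_p$. Then $M\mathcal L_p\subset\mathcal L_p$ and $\widetilde M\mathcal L_p\subset\mathcal L_{p+2}$.

With the convention $(j\,j)=\mathrm{id}$, define
$$(Tf)_j(\sigma)=\frac1n\sum_{k=1}^nf_j(\sigma\circ(j\,k)).$$
Each component of $T$ is essentially a Jucys–Murphy element. The operator $T$ is a self-adjoint contraction. It preserves each $\mathcal L_p$, fixes constant functions, and commutes with diagonal matrices.

**Lemma 3.1.** *For $1\le p<n$ and every $M\in M_n(\mathbb C)$,*
$$\big\|(1-T)M(1-T)|_{\mathcal L_p}\big\|\le4\|M\|_{(p)}+8\sqrt{p/n}\,\|M\|,\tag{5}$$
$$\big\|T\widetilde MT|_{\mathcal L_p}\big\|\le|\operatorname{tr}M|+|\langle M\xi,\xi\rangle|+7(p+2)^2n^{-1/2}\|M\|.\tag{6}$$

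*Proof.* Let $[n]_p$ be the set of $p$-tuples of distinct indices. Under either left or right translation, $\mathcal P_p$ is an equivariant image of a direct sum of copies of $\ell^2([n]_p)$. Hence each irreducible component of $\mathcal P_p$ occurs in $\ell^2([n]_p)$. So to bound an element of $M_n(\mathbb C)\otimes\mathbb C[\mathfrak S_n]$ on $\mathcal L_p$, it suffices to bound it on $\mathbb C^n\otimes\ell^2([n]_p)$.

*Proof of (5).* Work on $\mathbb C^n\otimes\ell^2([n]_p)$, where $T=\bigoplus_jT_j$ and $T_j=\frac1n\sum_k(j\,k)$. Let $N_j$ project onto the tuples containing $j$, and let $N=\bigoplus_jN_j$. Then $\sum_jN_j=p$. Decomposing according to the tuple shows that $\|NMN\|\le\|M\|_{(p)}$.

The transposition $(j\,k)$ fixes every tuple containing neither $j$ nor $k$. Hence
$$\|(1-T_j)(1-N_j)v\|\le\frac2n\sum_k\|N_kv\|\le2\sqrt{p/n}\,\|v\|.$$
So $\|(1-T)(1-N)\|\le2\sqrt{p/n}$. Now (5) follows from $\|1-T\|\le2$ and
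$$M=NMN+(1-N)M+NM(1-N).$$

*Proof of (6).* Put $s=p+1$. The unitary $(\mathcal Uf)(\sigma)=U_\sigma f(\sigma)$ maps $\mathcal L_p$ into $\mathcal L_s$, and $\mathcal U\widetilde M\mathcal U^*=M$. Since $\sigma\circ(j\,k)=(\sigma(j)\,\sigma(k))\circ\sigma$, the operator $\Gamma=\mathcal UT\mathcal U^*$ is given by
$$(\Gamma h)_a(\sigma)=\frac1n\sum_bh_b((a\,b)\circ\sigma).$$
It therefore suffices to bound $\Gamma M\Gamma$ on $\mathbb C^n\otimes\ell^2([n]_s)$, where
$$\Gamma(e_b\otimes e_x)=\frac1n\sum_ae_a\otimes e_{(a\,b)x}.$$

For $1\le l\le s$, let $Q_l$ project onto the basis vectors with $b=x_l$. Let $Q_0$ project onto those with $b\notin x$. These projections are orthogonal and sum to the identity.

Embed the space in $(\mathbb C^n)^{\otimes(s+1)}$, with tensor slots $0,\dots,s$. Let $\Pi_0$ project slot $0$ onto $\xi$. For $l\ge1$, let $\Pi_l$ project slots $0$ and $l$ onto $n^{-1/2}\sum_ae_a\otimes e_a$. Then
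$$\Pi_0(e_b\otimes e_x)=\frac1n\sum_ae_a\otimes e_x,\qquad\Pi_l(e_{x_l}\otimes e_x)=\frac1n\sum_ae_a\otimes e_{x[l\to a]},$$
where $x[l\to a]$ is $x$ with its $l$-th entry replaced by $a$.

On the range of $Q_l$, the formulas for $\Gamma$ and $\Pi_l$ agree except in the terms $a=x_m$ with $m\ne l$. For fixed $m$, that term in either formula is $1/n$ times an operator sending basis vectors to basis vectors, at most $n$ to one. It therefore has norm at most $n^{-1/2}$. With $\Theta=\sum_l\Pi_lQ_l$, we get
$$\|\Gamma-\Theta\|\le\epsilon:=2s(s+1)n^{-1/2}.$$
If $\epsilon>1$, then (6) is trivial. Otherwise $\|\Gamma M\Gamma-\Theta^*M\Theta\|\le3\epsilon\|M\|$.

It remains to bound $\Theta^*M\Theta$. Clearly $\Pi_0M\Pi_0=\langle M\xi,\xi\rangle\Pi_0$. If $l\ge1$ and $X$ acts trivially on slot $l$, then $\Pi_lX\Pi_l=X'\Pi_l$, where $X'$ is the normalized partial trace of $X$ over slot $0$. In particular, $\Pi_lM\Pi_l=(\operatorname{tr}M)\Pi_l$.

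For $m\ne l$, take $X=M\Pi_mM^*$. On the slots where it acts, $X$ is positive, has rank at most one, and has norm at most $\|M\|^2$. Thus $\|X'\|\le\|M\|^2/n$, which gives
$$\|\Pi_lM\Pi_m\|\le n^{-1/2}\|M\|.$$
The case $l=0$ follows by taking adjoints.

The terms $Q_l\Pi_lM\Pi_lQ_l$ act on orthogonal subspaces. Therefore
$$\|\Theta^*M\Theta\|\le\max\big(|\operatorname{tr}M|,|\langle M\xi,\xi\rangle|\big)+s(s+1)n^{-1/2}\|M\|,$$
and (6) follows. ∎

## 4. Sufficiency in Theorem A

Let $B=B_n$ be spread and $A=A_n$ balanced. We first treat unsigned permutations. The tuple $(A,U_\sigma BU_\sigma^*)$ is unitarily conjugate to $(\widetilde A,B)$, so we study the latter.

### 4.1 Exceptional coordinates

If $S$ is partitioned into $S_1,\dots,S_s$, then
$$\|M_S\|\le s\max_{i,j}\|M_{S_i\cup S_j}\|.\tag{7}$$
Splitting into pieces of size at most $\lfloor p/2\rfloor$ gives $\|M\|_{(Kp)}\le3K\|M\|_{(p)}$ for integers $K\ge1$ and $p\ge2$.

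Let $k_n$ be the least integer with $8^{k_n}\ge n$.

**Lemma 4.1.** *There are integers $K_n\to\infty$ with $K_n\le\log n$, and coordinate projections $Z_0=0,Z_1,\dots,Z_{k_n}=I$ with $\operatorname{rank}Z_k\le8^k$, with the following property. With $p_k=K_n(k+2)$, for every monomial $w$,*
$$\max_k\big\|Z_k^\perp w(B)^\circ Z_k^\perp\big\|_{(2p_k)}\to0.$$
*If $B$ is uniformly spread, we may instead take $p_k=K_n(k_n+2)$ for all $k$.*

*Proof.* Enumerate the monomials as $w_1,w_2,\dots$ and put $M_j=w_j(B)^\circ$. For $j\le k<k_n$, choose a maximal family of disjoint sets $S$ with $|S|\le k+2$ and $\|(M_j)_S\|>\kappa(M_j)$. By the definition of $\kappa$, it has fewer than $2^k$ members.

Let $Z_k$ project onto all coordinates in these families for $j\le k$. Its rank is at most $k(k+2)2^k\le8^k$. We have
$$\|Z_k^\perp M_jZ_k^\perp\|_{(k+2)}\le(j+1)\kappa(M_j).$$
For $j\le k$ this follows from maximality. For $j>k$ it follows from $\|M_j\|_{\max}\le\kappa(M_j)$.

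The quantity in the lemma is thus at most $6K_n(j+1)\kappa(M_j)$. This tends to zero for each $j$ if $K_n$ grows slowly enough. In the uniformly spread case, take $Z_k=0$ for $k<k_n$ and use the bound $6K_n\|M_j\|_{(k_n+2)}$. ∎

Since $p_k=O(\log^2n)$, Lemma 3.1 gives, for all monomials $v,w$ and uniformly in $k$,
$$\big\|T\,v(\widetilde A)^\circ\,T|_{\mathcal L_{2p_k}}\big\|\to0,\qquad\big\|(1-T)Z_k^\perp w(B)^\circ Z_k^\perp(1-T)|_{\mathcal L_{2p_k}}\big\|\to0.\tag{8}$$

### 4.2 Traces

**Lemma 4.2.** *For every $P$, almost surely $\operatorname{tr}P(\widetilde A,B)-\tau(P(A*B))\to0$.*

*Proof.* A transposition changes $P(\widetilde A,B)$ by a matrix of bounded rank and norm, so it changes the trace by $O(1/n)$. By Maurey's inequality, it suffices to treat expectations.

By successive centering, it suffices to show that the expected trace of
$$\beta\,\alpha_1\beta_1\cdots\beta_{m-1}\alpha_m\,\beta'\qquad(m\ge1)$$
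tends to zero. Here the $\alpha_i$ are centered monomials in $\widetilde A$, the $\beta_i$ are centered monomials in $B$, and $\beta,\beta'$ are bounded deterministic matrices. Since $T$ fixes constants, this expected trace equals
$$\frac1n\sum_j\big\langle T\alpha_1\beta_1\cdots\beta_{m-1}\alpha_mT\,\beta'e_j,\ \beta^*e_j\big\rangle_{\mathcal L}.$$

Insert $1=T+(1-T)$ between consecutive letters and expand. Each term contains a factor $T\alpha_iT$ or $(1-T)\beta_i(1-T)$. Otherwise the symbols would alternate $T,1-T,T,\dots$ and end with $1-T$, whereas the last symbol is $T$. That factor acts on a vector in $\mathcal L_{2m}$, so (8) with $k=0$ applies. ∎

### 4.3 A bound in low degree

In this subsection and the next, assume that $A_n\to a$ and $B_n\to b$. Fix a polynomial $P$ and $\eta>0$. Put
$$X=P(\widetilde A,B)^*P(\widetilde A,B),\qquad\nu=\|P(a,b)\|_*^2+\eta.$$
For a positive integer $L$, define the penalized random matrices
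$$X_k=X-L\sum_{\deg w\le L}w^*Z_kw,$$
where $w$ runs over the monomials in $(\widetilde A,B)$, including $1$.

**Lemma 4.3.** *There is an $L$ such that $\langle X_kf,f\rangle\le\nu\|f\|^2$ for all $n\ge L$, all $k\le k_n$ and all $f\in\mathcal L_{p_k}$.*

*Proof.* Suppose not. For each $L$, choose $n\ge L$, an index $k$ and a unit vector $f_L\in\mathcal L_{p_k}$ violating the inequality. Then $\langle Xf_L,f_L\rangle>\nu$, and $\|Z_kwf_L\|^2=O(1/L)$ for each fixed monomial $w$.

Take a Hilbert space ultraproduct of the spaces $\mathcal L$ as $L\to\infty$. We obtain a representation $\pi$ of $\mathcal C_0$, a self-adjoint contraction $T$, a projection $Z$ commuting with $T$, and a unit vector $f$. Restrict to the smallest closed subspace $\mathcal H$ that contains $f$ and is invariant under all these operators.

Since $p_k\to\infty$, any fixed product of the generators, $T$ and $Z$ sends $f_L$ into $\mathcal L_{2p_k}$ for large $L$. Hence (8) gives, on $\mathcal H$,
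$$T\pi(\mathcal A_1^\circ)T=0,\qquad(1-T)Z^\perp\pi(\mathcal A_2^\circ)Z^\perp(1-T)=0.$$
So the subspaces
$$\mathcal K_1=\overline{TZ^\perp\mathcal H},\qquad\mathcal K_2=Z^\perp\mathcal H\cap\ker T$$
satisfy the hypothesis of Lemma 2.1, and their sum is $Z^\perp\mathcal H$.

Since $Z\pi(\mathcal C_0)f=0$, this sum contains the invariant subspace $\mathcal H_0=\overline{\pi(\mathcal C_0)f}$. Lemma 2.1 now gives
$$\nu\le\|\pi(P(a,b))f\|^2\le\|P(a,b)\|_*^2,$$
a contradiction. ∎

### 4.4 Summing over scales

Increasing $L$ preserves Lemma 4.3. So assume also that $L\ge\deg P$ and that $\|X\|\le L$ always. Let $c$ be $L$ times the number of monomials of degree at most $L$. Then $X_k+c\ge0$, and the entries of $X_k$ lie in $\mathcal P_{4L}$. The compression of $X_k+c$ to $\mathcal L_{p_k}$ has norm at most $\nu+c$.

Let $n$ be large and put $m_k=\lfloor p_k/(4L)\rfloor-1$. If $\deg w\le L$, then $v=w^*e_j$ lies in $\mathcal L_{2L}$. The vectors $(X_k+c)^mv$ with $m\le m_k$ all lie in $\mathcal L_{p_k}$, so
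$$\mathbb E\|(X_k+c)^{m_k}v\|^2\le(\nu+c)^{2m_k}.$$

Let $\chi_k$ be the spectral projection of the matrix $X_k$ for $(\nu+\eta,\infty)$, and put $\theta=(\nu+c)/(\nu+\eta+c)<1$. Then
$$\mathbb E\|\chi_kw^*e_j\|^2\le\theta^{2m_k}.\tag{9}$$

Set $\ell_k=(\lambda_{\max}(X_k)-\nu-\eta)_+$. If $\ell_k>0$, a top unit eigenvector $g$ of $X_k$ lies in the range of $\chi_k$. Testing $X_{k+1}$ on $g$ gives
$$\ell_k-\ell_{k+1}\le\langle(X_k-X_{k+1})g,g\rangle\le L\sum_w\|Z_{k+1}wg\|^2\le L\sum_w\ \sum_{j:\,Z_{k+1}e_j=e_j}\|\chi_kw^*e_j\|^2.$$
If $\ell_k=0$, the resulting bound on $\ell_k-\ell_{k+1}$ is trivial.

We have $X_0=X$ and $X_{k_n}\le X-L\le0$, so $\ell_{k_n}=0$. Summing over $k$ and using (9),
$$\mathbb E\big(\|X\|-\nu-\eta\big)_+\le c\,\theta^{-4}\sum_{k<k_n}8^{k+1}\theta^{p_k/(2L)}.\tag{10}$$

The constants $c,\theta,L$ do not depend on $n$. Since $p_k\ge K_n(k+2)$ and $K_n\to\infty$, the right side tends to zero. In the uniformly spread case $p_k\ge\frac13K_n\log n$, so it is $o(n^{-2})$.

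### 4.5 Conclusion

Now drop the assumption that $A_n$ and $B_n$ converge. Every subsequence has a further subsequence along which they do. So (10) and Lemma 2.3(b) give, for all $P$ and $\varepsilon>0$,
$$\mathbb P\big(\|P(\widetilde A,B)\|>\|P(A*B)\|+\varepsilon\big)\to0.\tag{11}$$
In the uniformly spread case this probability is $o(n^{-2})$.

Consider a realization for which the conclusion of Lemma 4.2 and the bound
$$\limsup\big(\|P(\widetilde A,B)\|-\|P(A*B)\|\big)\le0$$
hold for all $P$ with coefficients in $\mathbb Q+i\mathbb Q$. They then hold for all $P$. By Lemma 2.3, $(\widetilde A,B)$ and $A*B$ have the same limit along every subsequence on which $A_n$ and $B_n$ converge. Hence $(\widetilde A,B)\approx A*B$.

In the uniformly spread case, almost every realization is of this kind, by Borel–Cantelli. In general, (11) shows that this is so along a further subsequence of any given subsequence, which gives convergence in probability. This proves the unsigned statements.

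Finally, let $A_n$ be arbitrary. Write $W=\Sigma U_\sigma$, where $\Sigma=\operatorname{diag}(s_i)$ consists of independent uniform signs. Then $(A,WBW^*)$ is unitarily conjugate to $(\Sigma A\Sigma,U_\sigma BU_\sigma^*)$. For $M=w(A)^\circ$, the Hanson–Wright inequality gives
$$\langle\Sigma M\Sigma\xi,\xi\rangle=\frac1n\sum_{i\ne j}M_{ij}s_is_j\to0\quad\text{almost surely.}$$
So $\Sigma A\Sigma$ is almost surely balanced. Conditioning on the signs proves that statement 1 implies statement 2, together with the almost sure version. ∎

## 5. Necessity in Theorem A

Statement 2 trivially implies statement 3. To show that statement 3 implies statement 1, we compare two bounds.

Let $d\in\mathcal A_1$ be a projection and let $x\in\mathcal A_2^\circ$. In a Fock representation, let $F_i$ project onto $\mathcal F_{\bar i}$. Then $F_1dF_1=\tau(d)F_1$ and $F_2xF_2=0$. Hence $\|dF_1\|\le\sqrt{\tau(d)}$ and $x=F_1x+F_2xF_1$. It follows that
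$$\|dxd\|_*\le2\sqrt{\tau(d)}\,\|x\|.\tag{12}$$

**Lemma 5.1.** *For every $\varepsilon>0$ there are $\delta\in(0,1)$ and $c>0$ such that the following holds for all large $n$. If $M\in M_n(\mathbb C)$ has $\kappa(M)\ge\varepsilon$, and $R$ is a uniformly random set of size $\lfloor\delta n\rfloor$, then*
$$\mathbb P\big(\|M_R\|\ge5\sqrt\delta\big)\ge c.$$

*Proof.* Choose an integer $s\ge3$ so large that $\delta=2\cdot2^{-s/2}$ satisfies $5\sqrt\delta\le\varepsilon/s$.

For some $k$ there are $2^k$ disjoint sets $S$ with $|S|\le k+2$ and $\|M_S\|\ge\varepsilon$. Split each into $s$ pieces of size at most $\lceil(k+2)/s\rceil$. By (7), each $S$ contains a set $S'$ with
$$|S'|\le2(k+2)/s+2,\qquad\|M_{S'}\|\ge\varepsilon/s.$$

Let $R'$ contain each index independently with probability $2^{-s/2}=\delta/2$. The $2^k$ events $S'\subset R'$ are independent, and each has probability at least $2^{-k-2-s}$. So one of them occurs with probability at least $1-\exp(-2^{-2-s})$.

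We can couple $R'$ and $R$ so that $R'\subset R$ whenever $|R'|\le\lfloor\delta n\rfloor$. This event has probability tending to one, which proves the lemma. ∎

Suppose $B_n$ is not spread. Then for some monomial $w$ and some $\varepsilon>0$, the matrices $M_n=w(B_n)^\circ$ satisfy $\kappa(M_n)\ge\varepsilon$ along a subsequence. We may assume that $\operatorname{tr}w(B_n)$ converges along it.

Take $\delta$ from Lemma 5.1, and let $A_n$ project onto the first $\lfloor\delta n\rfloor$ coordinates. The norm $\|A_nW_nM_nW_n^*A_n\|$ has the law of $\|(M_n)_R\|$. It is therefore at least $5\sqrt\delta$ with probability at least $c$. Since $\|M_n\|\le2$, the corresponding free norm is at most $4\sqrt\delta$, by (12). So statement 3 fails. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Rescale so that $C=1$, and replace $Y(u,n)$ by $0$ on the event $\|Y(u,n)\|>1$.

Assume (S). By independence and invariance, we may write $Y(u,n)=W_uB(u,n)W_u^*$. Here $B$ is a copy of $Y$, and the $W_u$ are independent uniform signed permutations, independent of $B$.

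To prove convergence in probability, we may pass to a subsequence on which the hypotheses hold almost surely, and then condition on $B$. So assume that each $B(u,n)$ is deterministic and spread.

Apply Theorem A to $W_u$, conditionally on $W_1,\dots,W_{u-1}$, with $A_n=(D,Y(1,n),\dots,Y(u-1,n))$. By induction on $u$ and (4),
$$(D,Y)\approx D*\big(B(1,n)*\dots*B(t,n)\big)\quad\text{in probability.}$$

Since the sets $I_q$ are nonempty, $D\to\mathsf p$ in $\mathcal A_1=\mathbb C^r$. Passing to a further subsequence, $B(1,n)*\dots*B(t,n)$ converges to a tuple $y'$ generating some $\mathcal A_2$. This tuple has the same moments as $y$. By Lemma 2.3(b),
$$(D,Y)\to(\mathsf p,y')\ \text{ in }(\mathcal C,\tau),\quad\text{in probability.}\tag{13}$$

Expanding a polynomial into reduced words uses only the moments of $\mathsf p$ and of $y'$. Hence
$$E_1(P(\mathsf p,y'))=\sum_q\psi_q(P(\mathsf p,y))\,\mathsf p_q.$$

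*Part (a).* If $d_q>0$, then (13) gives
$$\operatorname{tr}_qP(D,Y)\to d_q^{-1}\tau(\mathsf p_qP(\mathsf p,y'))=\psi_q(P(\mathsf p,y)).$$
If $d_q=0$, Lemma 2.2(a) gives $\mathsf p_qP(\mathsf p,y')\mathsf p_q=\psi_q(P(\mathsf p,y))\mathsf p_q$. Then (13) yields the norm statement in (a), and hence the convergence of $\operatorname{tr}_q$.

To identify the limit with the right side of (1), fix the laws $\mu_u$. Both expressions are polynomials in $(d_1,\dots,d_r)$ on the simplex. For $\psi_q$ this follows from the expansion into reduced words. For $\Psi_q$ it is [20, Proposition 5.3]. When all $d_q>0$, both equal $d_q^{-1}\tau(\mathsf p_q\,\cdot\,)$ evaluated on the symmetric blocks of free variables [20, Lemma 2.2 and Remark 5.2]. So they agree on the whole simplex.

*Part (b).* Under the spectral hypothesis, $B(u,n)\to y_u$ in $C(\operatorname{supp}\mu_u)$. Lemma 2.3(b) then gives $y'=y$, and $\tau_2$ is faithful. By (3) and the remark after it, $\|x\|_*=\max_q\|\pi_q(x)\|$. So (13) is the asserted norm convergence.

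Conversely, suppose (S) fails. Then some $M_n=(Y(u,n)^m)^\circ$ satisfies $\mathbb P(\kappa(M_n)\ge\varepsilon)\ge c'>0$ along a subsequence. Take $\delta$ and $c$ from Lemma 5.1, and a partition with $r=2$ and $|I_1|=\lfloor\delta n\rfloor$. By invariance,
$$\mathbb P\big(\|D_1M_nD_1\|\ge5\sqrt\delta\big)\ge cc'$$
along that subsequence. But the asserted limit of this norm is at most $4\sqrt\delta$, by (12). ∎

## 7. Proofs of the corollaries

*Proof of Corollary C.* Every positive power of $B_n$ equals $B_n$, so $B_n$ is uniformly spread. Condition on the sizes $|R|$, and let $D_R$ be the coordinate projection onto $R$. By Theorem A and Lemma 2.3(b), almost surely $(D_R,B_n)\to(d,b)$. Here $d,b$ are free projections of traces $\alpha,\beta$, and the trace is faithful.

The spectrum of $dbd$ in the corner of $d$ is $[r_-,r_+]$, together with $0$ if $\alpha>\beta$ and with $1$ if $\alpha+\beta>1$. Its law has a positive density on $(r_-,r_+)$ [27, §3.6]. The limit of the largest eigenvalue $\|D_RB_nD_R\|$ follows.

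For the smallest nonzero eigenvalue there are three cases.

* If $\alpha<\beta$, the smallest eigenvalue of $(B_n)_R$ is $1-\|D_R(I-B_n)D_R\|$, which tends to $r_->0$.
* If $\alpha>\beta$, exchange the two projections. The matrices $D_RB_nD_R$ and $B_nD_RB_n$ have the same nonzero eigenvalues.
* If $\alpha=\beta$, then $r_-=0$. Convergence of moments eventually gives eigenvalues in each interval $(0,\varepsilon)$. ∎

*Proof of Corollary D.* By Theorem A, it suffices to show that $\Phi W'B(\Phi W')^*$ is almost surely uniformly spread. Let $h=\|\Phi\|_{\max}$ and $M=w(B)^\circ$, so that $\|M\|\le2$. Each entry of $\Phi W'M(\Phi W')^*$ has the form
$$\sum_{i,j}x_i\bar z_j\,s_is_j\,M_{\sigma(i)\sigma(j)}.$$
Here $x,z$ are rows of $\Phi$, the $s_i$ are independent uniform signs, and $\sigma$ is an independent uniform permutation.

Given $\sigma$, the coefficient matrix has Hilbert–Schmidt norm at most $2h$ and operator norm at most $2h^2$. The Hanson–Wright inequality therefore controls the terms with $i\ne j$.

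The diagonal sum has mean zero, because $\operatorname{tr}M=0$. Order the indices so that $|x_iz_i|$ is nonincreasing. Maurey's inequality then applies with $c_i=8|x_iz_i|$, and $\sum_ic_i^2\le64h^2$.

So for $\varepsilon\le1$, an entry exceeds $\varepsilon/\log n$ in modulus with probability at most
$$8\exp\big(-c\varepsilon^2/(h\log n)^2\big).$$
Since $h=o((\log n)^{-3/2})$, this decays faster than every power of $n$. A union bound and Borel–Cantelli show that almost surely $\|\Phi W'M(\Phi W')^*\|_{\max}=o(1/\log n)$ for every $w$. ∎

## References

1. G. W. Anderson, B. Farrell, *Asymptotically liberating sequences of random unitary matrices*, Adv. Math. 255 (2014).
2. B. Au, G. Cébron, A. Dahlqvist, F. Gabriel, C. Male, *Large permutation invariant random matrices are asymptotically free over the diagonal*, arXiv:1805.07045.
3. A. S. Bandeira, M. T. Boedihardjo, R. van Handel, *Matrix concentration inequalities and free probability*, Invent. Math. 234 (2023).
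4. A. S. Bandeira, D. Kunisky, P. Nizić-Nikolac, L. Pesenti, R. Wang, *Matrix concentration and equivalent operators on Fock spaces*, arXiv:2610.01982.
5. S. Belinschi, H. Bercovici, M. Capitaine, *On the outlying eigenvalues of a polynomial in large independent random matrices*, IMRN (2021).
6. S. Belinschi, M. Capitaine, *Spectral properties of polynomials in independent Wigner and deterministic matrices*, J. Funct. Anal. 273 (2017).
7. C. Bordenave, B. Collins, *Eigenvalues of random lifts and polynomials of random permutation matrices*, Ann. of Math. 190 (2019).
8. T. Brailovskaya, R. van Handel, *Universality and sharp matrix concentration inequalities*, arXiv:2201.05142.
9. G. Cébron, A. Dahlqvist, F. Gabriel, *Freeness of type B and conditional freeness for random matrices*, arXiv:2205.01926.
10. C.-F. Chen, J. Garza-Vargas, J. A. Tropp, R. van Handel, *A new approach to strong convergence*, arXiv:2405.16026.
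11. B. Collins, T. Hasebe, N. Sakuma, *Free probability for purely discrete eigenvalues of random matrices*, J. Math. Soc. Japan 70 (2018).
12. B. Collins, C. Male, *The strong asymptotic freeness of Haar and deterministic matrices*, Ann. Sci. Éc. Norm. Supér. 47 (2014).
13. B. Farrell, *Limiting empirical singular value distribution of restrictions of discrete Fourier transform matrices*, J. Fourier Anal. Appl. 17 (2011).
14. P. Fima, E. Germain, *The KK-theory of amalgamated free products*, arXiv:1510.02418.
15. D. Gao, S. Kunnawalkam Elayavalli, *Toeplitz exactness for strong convergence*, arXiv:2604.14106.
16. U. Haagerup, S. Thorbjørnsen, *A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group*, Ann. of Math. 162 (2005).
17. K. Hasegawa, *Bass–Serre trees of amalgamated free product C\*-algebras*, arXiv:1609.08837.
18. D. Kunisky, *Generic MANOVA limit theorems for products of projections*, arXiv:2301.09543.
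19. R. Latała, R. van Handel, P. Youssef, *The dimension-free structure of nonhomogeneous random matrices*, Invent. Math. 214 (2018).
20. R. Lenczewski, *Limit distributions of random matrices*, Adv. Math. 263 (2014).
21. M. Magsino, D. G. Mixon, H. Parshall, *Kesten–McKay law for random subensembles of Paley equiangular tight frames*, Constr. Approx. 53 (2021).
22. C. Male, *The norm of polynomials in large random and deterministic matrices*, with an appendix by D. Shlyakhtenko, Probab. Theory Related Fields 154 (2012).
23. M. Rudelson, R. Vershynin, *Hanson–Wright inequality and sub-gaussian concentration*, Electron. Commun. Probab. 18 (2013).
24. D. Shlyakhtenko, *Free probability of type B and asymptotics of finite-rank perturbations of random matrices*, arXiv:1509.08841.
25. P. Skoufranis, *On a notion of exactness for reduced free products of C\*-algebras*, J. Reine Angew. Math. 700 (2015).
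26. J. A. Tropp, *The random paving property for uniformly bounded matrices*, Studia Math. 185 (2008).
27. D. Voiculescu, K. Dykema, A. Nica, *Free Random Variables*, Amer. Math. Soc., 1992.
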